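\documentclass{amsart}
\usepackage[hmargin=3.2cm,vmargin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\F}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\bs}{\backslash}
\newcommand{\inv}{^{-1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}

\title[Absence of singular spectrum]{Absence of singular spectrum for tempered locally symmetric spaces}
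\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G$ be a Zariski dense, torsion-free, discrete subgroup of a semisimple group $G$ of any rank. We prove that the Laplacian of $\G\bs G/K$ has purely absolutely continuous spectrum as soon as the bottom of its spectrum equals that of $G/K$, that is, as soon as $L^2(\G\bs G)$ is tempered. The group need not be finitely generated, and nothing is assumed about its action at infinity. For tempered quotients this answers questions of Weich--Wolf and of Edwards--Fraczyk--Lee--Oh on $L^2$-eigenvalues. Without temperedness we show that all principal joint eigenvalues lie within bounded distance of the walls, unless the orbits of $\G$ have more than half of the volume growth in every regular direction.
\end{abstract}

\maketitle

\section{Introduction}

Consider a complete hyperbolic surface $\G\bs\mathbb H$ of infinite area and its positive Laplacian $\Delta$. When $\G$ is finitely generated, the spectrum of $\Delta$ is completely understood. Below $1/4$ it consists of finitely many eigenvalues. In $[1/4,\infty)$ there are no eigenvalues, by Patterson \cite{Pat75}, and the spectrum is absolutely continuous, by Lax and Phillips \cite{LP}. See \cite{BO00} for other spaces of rank one. The proofs rely on the explicit geometry of the ends, and on a part of the boundary where $\G$ acts discontinuously.

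Now let $X=G/K$ be a Riemannian symmetric space of non-compact type and of any rank, and let $\G\subset G$ be discrete and torsion-free. The Laplacian of $\G\bs X$ belongs to the commutative algebra $\mathbb D(G/K)$ of invariant differential operators. The joint $L^2$-eigenvalues of this algebra are parametrized by $\lambda\in\fa_\C^*$, and those in $i\fa^*$ are called \emph{principal}. (The notation is fixed in Section~\ref{sec:prelim}.) For compact quotients the principal eigenvalues obey a Weyl law \cite{DKV}.

Much less is known in infinite volume. Weich and Wolf \cite{WW} excluded principal eigenvalues whenever $\G$ has a wandering point in the boundary of the geodesic or the maximal Satake compactification. They asked whether this dynamical hypothesis can be replaced by infinite volume. Edwards, Fraczyk, Lee and Oh \cite{EFLO} considered Zariski dense subgroups of infinite covolume in groups without rank one factors. They proved that the bottom of the spectrum of $\Delta$ is not an eigenvalue, and asked whether $\Delta$ can have any eigenvalue at all \cite[Question~1.1]{EFLO}. In higher rank this does not reduce to the question about joint eigenvalues, because an eigenspace of $\Delta$ may carry continuous joint spectrum.

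A parallel line of work \cite{EO,WW2,LWW} concerns temperedness. Lutsko, Weich and Wolf \cite[Cor.~1.3]{LWW} proved that the following conditions are equivalent, where $\psi_\G$ denotes Quint's growth indicator function \cite{Qui02}:
\begin{equation}\label{eq:tempered}
\inf\spec(\Delta)=\|\rho\|^2
\iff \psi_\G\le\rho
\iff L^2(\G\bs G)\text{ is tempered}.
\end{equation}
Here $\|\rho\|^2$ is the bottom of the spectrum on $X$. They verified \eqref{eq:tempered} for Borel Anosov subgroups of almost all groups of higher rank, and deduced from \cite{WW} that these quotients have no joint eigenvalues.

On its face, \eqref{eq:tempered} restricts only the location of the spectrum. Our main result is that it also determines the spectral type.

\begin{theorem}\label{thm:main}
Let $G$ be a connected semisimple real algebraic group without compact factors, and let $\G\subset G$ be a Zariski dense, torsion-free, discrete subgroup. If $\inf\spec(\Delta)=\|\rho\|^2$ on $L^2(\G\bs X)$, then $\Delta$ has purely absolutely continuous spectrum. So does every symmetric elliptic operator of positive order in $\mathbb D(G/K)$.

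In particular, $\G\bs X$ has no $L^2$-eigenvalues of $\Delta$ and no joint $L^2$-eigenvalues.
\end{theorem}

The conclusion is that of Patterson and Lax--Phillips, but $\G$ may be infinitely generated, it may act minimally on the Furstenberg boundary, and the injectivity radius may tend to zero. For surfaces the theorem says that an embedded eigenvalue, or any singular continuous spectrum, forces the existence of spectrum below $1/4$.

The threshold $\|\rho\|^2$ cannot be lowered in general (see Section~\ref{sec:examples}). If $\psi_\G<\rho$ away from the origin, absolute continuity can be obtained by summing kernels over $\G$. Under \eqref{eq:tempered} alone these sums can diverge, and $\psi_\G$ can equal $\rho$ on the whole Weyl chamber.

Our second result allows non-tempered quotients. Let $o=eK$, let $\kappa\colon G\to\overline{\fa_+}$ be the Cartan projection, and let $X\cup X(\infty)$ be the geodesic compactification.

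\begin{theorem}\label{thm:sparse}
Let $G$ be as above and let $\G\subset G$ be any torsion-free discrete subgroup. Suppose that some point of $X(\infty)$ has a neighborhood $\mathcal U$ in $X\cup X(\infty)$ such that
\begin{equation}\label{eq:sparse}
\sum_{\g\in\G,\ \g o\in\mathcal U}e^{-s\rho(\kappa(\g))}<\infty\qquad\text{for some }0\le s<1.
\end{equation}
Then there is $R>0$ such that every principal joint $L^2$-eigenvalue of $\G\bs X$ lies within distance $R$ of a root hyperplane.
\end{theorem}

Condition \eqref{eq:sparse} holds whenever the limit set $\overline{\G o}\cap X(\infty)$ is not all of $X(\infty)$. No proper discontinuity at infinity is required. Together the two theorems show that eigenvalues distributed as for a cocompact lattice force $\G$ to be large in every direction.

\begin{corollary}\label{cor:large}
Let $\G\subset G$ be Zariski dense, torsion-free and discrete. If $\G\bs X$ has principal joint $L^2$-eigenvalues arbitrarily far from the root hyperplanes, then the limit set of $\G$ is $X(\infty)$ and $\psi_\G>\rho$ on all of $\fa_+$.
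\end{corollary}

We do not settle the questions of \cite{WW} and \cite{EFLO} for non-tempered quotients. For these, Theorem~\ref{thm:sparse} says nothing about eigenvalues near the walls, which \cite{WW} excludes under the wandering hypothesis.

\emph{Outline of the proof and the article.}
A positive eigenfunction of $\Delta$ with eigenvalue $\|\rho\|^2$ provides conformal measures of dimension $\rho$. They define an $A$-invariant Bowen--Margulis--Sullivan measure $m$ on $\G\bs G/M$, which is usually infinite (Section~\ref{sec:prelim}). In Section~\ref{sec:coefficients} we show that the matrix coefficients of $L^2(\G\bs G)$, multiplied by $e^\rho$, agree with matrix coefficients of $A$ on $L^2(m)$ up to an error that is exponentially small in regular directions. This is a quantitative form of a comparison due to Roblin \cite{Rob03}, which was used in higher rank in \cite{ELO}.

In Section~\ref{sec:singular} we study the spectrum of $A$ on $L^2(m)$, without any ergodicity or mixing assumption. Functions with mean zero along stable or unstable horospheres have exponentially decaying correlations. By the theorem of F.~and M.~Riesz, used microlocally as in \cite{Bru89}, their spectral measures are absolutely continuous in every regular direction. This step imitates the classical proof that Kolmogorov systems have Lebesgue spectrum. The remaining functions are $A$-invariant, by Babillot's cross-ratio argument \cite{Bab02} and a theorem of Benoist \cite{Ben00}. Their contribution disappears when we clear the poles of the $\mathbf c$-function.

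Theorem~\ref{thm:sparse} is proved in Section~\ref{sec:nontempered}. There a Gaussian multiplier suppresses the non-tempered spectrum, and we conclude as in \cite{WW} with a uniqueness theorem of van den Ban and Schlichtkrull. Section~\ref{sec:examples} contains examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Symmetric spaces}
Fix an Iwasawa decomposition $G=KAN^+$. Let $N^-$ be the opposite horospherical subgroup and $M=Z_K(A)$. We write $\fa$ for the Lie algebra of $A$ and $r$ for its dimension. The restricted roots, the positive roots and the simple roots are $\Sigma\supset\Sigma^+\supset\Pi$. The Weyl group is $W$, the open positive chamber is $\fa_+$, and $\rho$ is the half sum of the positive roots with multiplicities. Norms come from the Killing form. For $H\in\fa$ put
\[
a_H=\exp H,\qquad \omega(H)=\min_{\alpha\in\Pi}\alpha(H).
\]
If $H\in\fa_+$ and $n^\pm$ stay in compact subsets of $N^\pm$, then $a_H\inv n^+a_H$ and $a_Hn^-a_H\inv$ are within $O(e^{-\omega(H)})$ of the identity. A \emph{regular cone} is a closed cone contained in $\fa_+\cup\{0\}$. On such a cone $\omega(H)\ge c\|H\|$ for some $c>0$.

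\subsection{Invariant differential operators}
We refer to \cite{Hel84,GV88} for this subsection. Let $\HC\colon\mathbb D(G/K)\to\mathrm{Poly}(\fa^*_\C)^W$ be the Harish-Chandra isomorphism, and let $\varphi_\lambda$ be the spherical function with parameter $\lambda\in\fa_\C^*$. If $\varphi_\lambda$ is positive definite, then
\begin{equation}\label{eq:unitary}
\|\Re\lambda\|\le\|\rho\|\qquad\text{and}\qquad-\bar\lambda\in W\lambda .
\end{equation}
In particular $\Re\lambda=0$ whenever $\Im\lambda$ is regular.

Let $\mathsf R$ be the right regular representation on $L^2(\G\bs G)$. For $\psi\in L^2(\G\bs X)$, the Bochner--Godement theorem gives a finite positive measure $\sigma_\psi$ on the positive definite parameters in $\fa_\C^*/W$ such that
\[
\langle\mathsf R(g)\psi,\psi\rangle=\int\varphi_\lambda(g)\,d\sigma_\psi(\lambda).
\]
A symmetric $D\in\mathbb D(G/K)$ is essentially self-adjoint on $C_c^\infty(\G\bs X)$, and its spectral measure at $\psi$ is the image of $\sigma_\psi$ under $\HC(D)$; see \cite[Section~3]{WW2}. If $\psi\in C_c^\infty(\G\bs X)$, all moments of $\sigma_\psi$ are finite. Under \eqref{eq:tempered}, $\sigma_\psi$ is supported on $i\fa^*/W$.

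Let $\mathbf c$ be Harish-Chandra's $\mathbf c$-function. For $\nu\in\fa^*$ let $\varpi(\nu)=\prod\langle\alpha,\nu\rangle$, the product over the indivisible positive roots. By the Gindikin--Karpelevich formula,
\[
\mathbf b(\nu)=\varpi(\nu)\,\mathbf c(i\nu)
\]
is smooth, polynomially bounded and \emph{nowhere zero} on $\fa^*$. The constant term
\[
\theta(\nu,H)=\sum_{w\in W}\mathbf c(iw\nu)\,e^{iw\nu(H)}
\]
extends to a smooth function on $\fa^*\times\fa$ of polynomial growth. We use Harish-Chandra's estimate \cite[Ch.~5]{GV88}, which is uniform across the walls of $\fa^*$. There are $C,d,c>0$ such that
\begin{equation}\label{eq:constantterm}
\bigl|e^{\rho(H)}\varphi_{i\nu}(a_H)-\theta(\nu,H)\bigr|\le C(1+\|\nu\|)^d(1+\|H\|)^de^{-c\,\omega(H)}
\end{equation}
for all $\nu\in\fa^*$ and all $H$ with $\omega(H)\ge1$.

\subsection{The Furstenberg boundary}
Put $\F^\pm=G/MAN^\pm$, and let $g^\pm$ be the class of $g\in G$ in $\F^\pm$. Define $b^\pm(g)\in\fa$ by $g\in K\exp(b^\pm(g))N^\pm$. Then
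\[
b^\pm(gn^\pm a_H)=b^\pm(g)+H\qquad(n^\pm\in N^\pm).
\]
The Iwasawa cocycles are $\beta^\pm(g,h^\pm)=b^\pm(gh)-b^\pm(h)$.

Pairs of the form $(g^+,g^-)$ are called \emph{opposite}. They form a Zariski open set $\cO\subset\F^+\times\F^-$. Each of the maps $gM\mapsto(g^+,g^-,b^\pm(g))$ is a diffeomorphism $G/M\to\cO\times\fa$. The fibers of $gM\mapsto(g^\pm,b^\pm(g))$ are the horospheres $gN^\pm M$. The difference $b^+(g)-b^-(g)$ is a smooth function $q(g^+,g^-)$ on $\cO$, and
\begin{equation}\label{eq:q}
q(g\xi,g\eta)=q(\xi,\eta)+\beta^+(g,\xi)-\beta^-(g,\eta).
\end{equation}
If $\G$ is Zariski dense, then we have the following general position property.
\begin{equation}\label{eq:generic}
\parbox{0.8\textwidth}{For finitely many $\xi_i\in\F^+$ and $\eta_j\in\F^-$ there is $\g\in\G$ such that all pairs $(\xi_i,\g\eta_j)$ are opposite.}
\end{equation}

\subsection{Conformal measures}
A pair of nonzero finite positive measures $\mu^\pm$ on $\F^\pm$ is \emph{$s$-conformal} for $\G$ if
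\begin{equation}\label{eq:conformal}
\int h(\g\xi)\,e^{\mp s\rho(\beta^\pm(\g,\xi))}\,d\mu^\pm(\xi)=\int h\,d\mu^\pm
\qquad(\g\in\G,\ h\in C(\F^\pm)).
\end{equation}
Such a pair defines a Radon measure on $G/M$,
\begin{equation}\label{eq:BMS}
dm(g)=e^{s\rho(b^+(g)-b^-(g))}\,d\mu^+(g^+)\,d\mu^-(g^-)\,db^+(g).
\end{equation}
It is left $\G$-invariant and right $A$-invariant. We also write $m$ for the induced measure on $\G\bs G/M$. The $K$-invariant probability measures are $2$-conformal for all of $G$. For them \eqref{eq:BMS} is a $G$-invariant measure, which we use to normalize Haar measure.

\begin{lemma}\label{la:conformal}
Under the assumptions of Theorem~\ref{thm:main} there is a $1$-conformal pair $\mu^\pm$. Moreover, there are nonnegative $\chi^\pm\in C_c^\infty(\cO)$ such that
\[
\int\chi^+(\xi,\eta')\,d\mu^-(\eta')=\int\chi^-(\xi',\eta)\,d\mu^+(\xi')=1
\qquad\text{for all }\xi\in\F^+,\ \eta\in\F^-.
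\]
\end{lemma}

\begin{proof}
By \cite[Theorem~2.1]{Sul87} there is a positive function $u$ on $\G\bs X$ with $\Delta u=\|\rho\|^2u$. By a theorem of Karpelevich \cite{Kar65} (see also \cite{GJT}), every positive solution of this equation on $X$ has the form
\[
u(go)=\int e^{-\rho(\beta^+(g\inv,\xi))}\,d\mu^+(\xi)
\]
for a unique finite positive measure $\mu^+$. Uniqueness and the $\G$-invariance of $u$ give \eqref{eq:conformal}. The same theorem for $G=KAN^-$ gives $\mu^-$.

The supports of $\mu^\pm$ are $\G$-invariant. By \eqref{eq:generic}, every point of $\F^\pm$ is opposite to a point of $\supp\mu^\mp$. By compactness of $\F^\pm$ there is a nonnegative $\chi\in C_c^\infty(\cO)$ whose two partial integrals are positive everywhere. These integrals are smooth, and dividing $\chi$ by them gives $\chi^\pm$.
\end{proof}

\section{Matrix coefficients}\label{sec:coefficients}

Given an $s$-conformal pair and $f\in C_c^\infty(G/M)$, define the horospherical transforms $\cH^\pm f\in C_c^\infty(\F^\pm\times\fa)$ by
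\[
\cH^\pm f(\xi,b)=\int_{g^\pm=\xi,\ b^\pm(g)=b}f(g)\,e^{\mp s\rho(b^\mp(g))}\,d\mu^\mp(g^\mp).
\]
For the pair of Lemma~\ref{la:conformal}, the transform $\cH^\pm$ has a right inverse which preserves positivity:
\begin{equation}\label{eq:rightinverse}
\mathcal S^\pm F(g)=F(g^\pm,b^\pm(g))\,\chi^\pm(g^+,g^-)\,e^{\pm\rho(b^\mp(g))}.
\end{equation}
The next lemma shows that, to leading order, the contribution of a single group element to a correlation depends only on these transforms.

\begin{lemma}\label{la:single}
Fix an $s$-conformal pair and a compact set $\cC=\cC M\subset G$. Let $f_1,f_2\in C_c^\infty(G/M)$ be supported in $\cC/M$. Suppose that $\g=xa_Hy\inv\in\G$ with $x,y\in\cC$ and $\omega(H)$ large. Then
\begin{multline}\label{eq:single}
e^{s\rho(H)}\int_{G/M}f_1(\g\inv ga_H)f_2(g)\,dm(g)\\
=\int_\fa\cH^-f_1(y^-,b^-(y)+v)\,\cH^+f_2(x^+,b^+(x)+v)\,dv+O(e^{-\omega(H)}),
\end{multline}
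uniformly in $x$, $y$ and $H$.
\end{lemma}

\begin{proof}
Put $g'=\g\inv ga_H$, so that $b^+(g)+H=\beta^+(\g,g'^+)+b^+(g')$. We use the variables $(\xi,\eta,b)=(g'^+,g^-,b^+(g))$. By \eqref{eq:conformal},
\[
e^{s\rho(H)}dm(g)=e^{s\rho(b^+(g'))}e^{-s\rho(b^-(g))}\,d\mu^+(\xi)\,d\mu^-(\eta)\,db.
\]
Let $F_1$ be the function $f_1e^{s\rho(b^+)}$ in the coordinates $(g^+,g^-,b^-)$. Let $F_2$ be $f_2e^{-s\rho(b^-)}$ in the coordinates $(g^+,g^-,b^+)$. Extended by zero, both lie in $C_c^\infty(\F^+\times\F^-\times\fa)$. The left side and the main term of \eqref{eq:single} are the integrals against $d\mu^+d\mu^-db$ of, respectively,
\begin{align}
&F_1(\xi,g'^-,b^-(g'))\,F_2(g^+,\eta,b),\label{eq:int1}\\
&F_1(\xi,y^-,b^-(y)+b-b^+(x))\,F_2(x^+,\eta,b).\label{eq:int2}
\end{align}

We claim that both expressions vanish unless $(\xi,\eta,b)$ corresponds to a point
\begin{equation}\label{eq:form}
gM=x(a_Hn^-a_H\inv)\,n^+a_vM,\qquad g'M=y\,n^-(a_H\inv n^+a_H)\,a_vM,
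\end{equation}
with $n^\pm\in N^\pm$ and $v\in\fa$ in fixed compact sets. At such points
\[
g^+=x^+,\qquad g'^-=y^-,\qquad b^+(g)=b^+(x)+v,\qquad b^-(g')=b^-(y)+v,
\]
each up to $O(e^{-\omega(H)})$. Since $F_1$ and $F_2$ are Lipschitz and $b$ stays bounded, the claim implies the lemma.

Suppose that \eqref{eq:int1} is nonzero. Then $h=x\inv g$ and $a_H\inv ha_H=y\inv g'$ stay in a compact set. Let $e$ span the top exterior power of $\operatorname{Lie}N^+$ in the exterior algebra of $\operatorname{Lie}G$. The line $\R e$ is the weight space of the highest weight $2\rho$, and its stabilizer is $MAN^+$. Decompose $he=\sum_\tau e_\tau$ into $\fa$-weight vectors. Since
\[
a_H\inv ha_He=\sum_\tau e^{(2\rho-\tau)(H)}e_\tau
\]
is bounded, $e_\tau=O(e^{-\omega(H)})$ for $\tau\ne2\rho$. Hence $h^+$ is close to the base point of $\F^+$, and $hM=\bar n\,n^+a_vM$ with $\bar n\in N^-$ and all factors bounded. As $a_H\inv ha_H$ is bounded, so is $n^-=a_H\inv\bar na_H$. This is \eqref{eq:form}.

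Suppose that \eqref{eq:int2} is nonzero. Then $\xi=(yn^-)^+$ and $\eta=(xn)^-$ with bounded $n^-\in N^-$ and $n\in N^+$. Put $\bar n=a_Hn^-a_H\inv$. Then $\g\xi=(x\bar n)^+$. Since $\bar n$ is close to the identity, $\eta=(x\bar nn^+)^-$ with bounded $n^+\in N^+$. Since $b$ is bounded, we obtain \eqref{eq:form} again.
\end{proof}

From now until the end of Section~\ref{sec:singular} we make the assumptions of Theorem~\ref{thm:main}. The symbols $m$ and $\cH^\pm$ refer to the pair of Lemma~\ref{la:conformal}. Let
\[
U(H)\Psi=\Psi(\,\cdot\,a_H)
\]
be the unitary representation of $\fa$ on $L^2(\G\bs G/M,m)$. For $f\in C_c^\infty(G/M)$ put $f^\G=\sum_{\g\in\G}f(\g\,\cdot\,)$. For real $f_1,f_2$, unfolding gives
\begin{equation}\label{eq:unfold}
\langle U(H)f_1^\G,f_2^\G\rangle_m=\sum_{\g\in\G}\int_{G/M}f_1(\g\inv ga_H)f_2(g)\,dm(g).
\end{equation}

\begin{proposition}\label{prop:comparison}
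For every real $\psi\in C_c^\infty(\G\bs X)$ there are $\Psi_1,\Psi_2\in L^2(m)$ such that, for $\omega(H)$ large,
\[
e^{\rho(H)}\langle\mathsf R(a_H)\psi,\psi\rangle=\langle U(H)\Psi_1,\Psi_2\rangle_m+O(e^{-\omega(H)}).
\]
\end{proposition}

\begin{proof}
We first prove a version of the shadow lemma. For every compact $\cC\subset G$ and large $\omega(H)$,
\begin{equation}\label{eq:shadow}
\#(\G\cap\cC a_H\cC\inv)=O(e^{\rho(H)}).
\end{equation}
By \eqref{eq:rightinverse} we can choose $f_1,f_2\ge0$ for which the main term of \eqref{eq:single} is at least $1$ for all $x,y\in\cC$. Apply Lemma~\ref{la:single} with a larger compact set. It shows that each element counted in \eqref{eq:shadow} contributes at least $e^{-\rho(H)}/2$ to \eqref{eq:unfold}. The left side of \eqref{eq:unfold} is bounded, so \eqref{eq:shadow} follows.

Now write $\psi=f^\G$ with real $f\in C_c^\infty(X)$. Let $\cH_0^\pm$ be the transforms for the $K$-invariant $2$-conformal pair, and put
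\[
f_1=\mathcal S^-\cH_0^-f,\qquad f_2=\mathcal S^+\cH_0^+f,\qquad\Psi_j=f_j^\G.
\]
Let $\cC/M$ contain the supports of $f$, $f_1$ and $f_2$. Unfold both correlations. In either sum only the elements $\g=xa_Hy\inv$ with $x,y\in\cC$ contribute.

For each such $\g$ apply Lemma~\ref{la:single} twice, with the same $x$ and $y$: once to $(f,f)$ and Haar measure, and once to $(f_1,f_2)$ and $m$. By construction the two main terms coincide. Summing over $\g$ and using \eqref{eq:shadow}, we get
\[
e^{2\rho(H)}\langle\mathsf R(a_H)\psi,\psi\rangle-e^{\rho(H)}\langle U(H)\Psi_1,\Psi_2\rangle_m=O(e^{\rho(H)-\omega(H)}).\qedhere
\]
\end{proof}

\section{Absence of singular spectrum}\label{sec:singular}

\subsection{Narrow sets}
We regard the differential of a function on $\fa^*$ as an element of $\fa$.

\begin{definition}
A Borel set $Z\subset\fa^*$ is \emph{narrow} if $Z\subset p\inv(\mathcal N)$, where $\mathcal N\subset\R$ is a Borel set of Lebesgue measure zero and $p$ is a smooth real function on an open set $O\subset\fa^*$ with $dp(O)\subset\fa_+$.
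\end{definition}

The Fourier transform of a finite measure $\tau$ on $\fa^*$ is $\hat\tau(H)=\int e^{i\nu(H)}d\tau(\nu)$. We use the same convention for tempered distributions.

\begin{lemma}\label{la:riesz}
Let $T$ be a tempered distribution on $\fa^*$. Assume that $\hat T$ is a continuous function of polynomial growth which decays rapidly on every regular cone. Let $Q$ be a polynomial such that $QT$ is a locally finite complex measure. Then $|QT|(Z)=0$ for every narrow set $Z$.
\end{lemma}

\begin{proof}
Let $p$, $O$ and $\mathcal N$ be as in the definition, and let $\chi\in C_c^\infty(O)$. The compactly supported measure $p_*(\chi QT)$ on $\R$ has Fourier transform
\[
J(t)=\int_\fa\hat T(H)\,k_t(H)\,dH,\qquad
k_t(H)=(2\pi)^{-r}\int Q(\nu)\chi(\nu)\,e^{i(tp(\nu)-\nu(H))}\,d\nu.
\]
Let $\mathcal K\subset\fa_+$ be a compact neighborhood of $dp(\supp\chi)$, and let $t\to+\infty$. On $t\mathcal K$ the function $k_t$ is bounded and $\hat T=O(t^{-\infty})$. Outside $t\mathcal K$ we have $\|t\,dp-H\|\ge c(t+\|H\|)$ on $\supp\chi$, so integration by parts gives $k_t(H)=O((t+\|H\|)^{-\infty})$. Thus $J(t)=O(t^{-\infty})$. Replacing $\chi$ by $p^j\chi$ gives the same bound for all derivatives of $J$.

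Hence $J$ agrees on $[0,\infty)$ with a Schwartz function. By the theorem of F.~and M.~Riesz, a finite measure on $\R$ whose Fourier transform vanishes on a half-line is absolutely continuous. So $p_*(\chi QT)$ is absolutely continuous, and $\int_{p\inv(\mathcal N)}\chi\,d(QT)=0$. Since $\chi$ is arbitrary, the restriction of $QT$ to $p\inv(\mathcal N)$ vanishes.
\end{proof}

\begin{lemma}\label{la:strata}
Let $p$ be a real polynomial on $\fa^*$ which is not constant on any affine line parallel to a root. If $\mathcal N\subset\R$ is a Borel null set, then $p\inv(\mathcal N)$ is a countable union of $W$-translates of narrow sets.
\end{lemma}

\begin{proof}
We prove the statement for $S\cap p\inv(\mathcal N)$, where $S$ is semialgebraic, by induction on $\dim S$. After a finite decomposition we may assume that $S$ is a smooth submanifold. Consider the semialgebraic set
\[
S'=\{\nu\in S\mid\text{there is }\alpha\in\Sigma\text{ with }\alpha\in T_\nu S\text{ and }\alpha(dp(\nu))=0\}.
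\]
If $\dim S'=\dim S$, then a single root $\alpha$ has these two properties on a nonempty open subset of $S$. Then $S$ contains a segment parallel to $\alpha$ on which $p$ is constant, which is impossible. So $S'$ is empty or has smaller dimension, and the induction hypothesis applies to it.

Let $\nu\in S\smallsetminus S'$. The affine space $dp(\nu)+(T_\nu S)^\perp\subset\fa$ is contained in no hyperplane $\ker\alpha$, so it contains a regular element. Hence there is a smooth function $\tilde p$ on a neighborhood $O$ of $\nu$ which agrees with $p$ on $S\cap O$ and whose differential stays in one open Weyl chamber. Thus $S\cap O\cap p\inv(\mathcal N)$ is a $W$-translate of a narrow set. Countably many such $O$ cover $S\smallsetminus S'$.
\end{proof}

\subsection{The Weyl chamber flow}
Write $U(H)=\int_{\fa^*}e^{i\nu(H)}\,d\mathsf E(\nu)$ with a projection-valued measure $\mathsf E$.

\begin{proposition}\label{prop:flow}
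For every narrow set $Z$ we have $\mathsf E(Z\smallsetminus\{0\})=0$.
\end{proposition}

\begin{proof}
Let $\Phi$ be in the range of $\mathsf E(Z)$, regarded as a $\G$-invariant function on $G/M$. We have to show that $\Phi$ is $A$-invariant.

\emph{Step 1: $\Phi$ is constant along both families of horospheres.}
Let $f_1,f_2\in C_c^\infty(G/M)$ be real with $\cH^+f_2=0$. Then $f_2$ is $m$-orthogonal to every bounded function of $(g^+,b^+(g))$. Two points of $\supp f_2$ with the same value of $(g^+,b^+)$ have the form $gM$ and $gnM$ with bounded $n\in N^+$. Since $f_1^\G$ is smooth and compactly supported on $\G\bs G$,
\[
f_1^\G(gna_H)-f_1^\G(ga_H)=O(e^{-\omega(H)})\qquad(H\in\fa_+).
\]
Therefore $\langle U(H)f_1^\G,f_2^\G\rangle_m=O(e^{-\omega(H)})$. Lemma~\ref{la:riesz} with $Q=1$ gives $\langle\mathsf E(Z)f_1^\G,f_2^\G\rangle_m=0$. The functions $f_1^\G$ span a dense subspace, so $\Phi\perp f_2^\G$.

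Take $f_2=f-\mathcal S^+\cH^+f$ with arbitrary real $f\in C_c^\infty(G/M)$. We conclude that $\Phi(g)=\Phi^+(g^+,b^+(g))$ almost everywhere, where $\Phi^+$ is the average of $\Phi$ over the horosphere against $\chi^+d\mu^-$.

Exchanging the roles of $f_1$ and $f_2$, and using $U(H)^*=U(-H)$, we find in the same way that $\Phi(g)=\Phi^-(g^-,b^-(g))$. Thus for almost every $(\xi,\eta)\in\cO$,
\begin{equation}\label{eq:hopf}
\Phi^+(\xi,\,\cdot\,)=\Phi^-(\eta,\,\cdot-q(\xi,\eta))\qquad\text{in }L^1_{\mathrm{loc}}(\fa).
\end{equation}

\emph{Step 2: cross-ratios are periods.}
Call $(\xi,\xi',\eta,\eta')$ admissible if both $\xi$ and $\xi'$ are opposite to both $\eta$ and $\eta'$. In this case put
\[
[\xi,\xi';\eta,\eta']=q(\xi,\eta)-q(\xi',\eta)+q(\xi',\eta')-q(\xi,\eta').
\]
By \eqref{eq:q} this expression is $G$-invariant. Let $S^\pm=\supp\mu^\pm$, and let $L\subset\fa$ be the closed subgroup generated by its values on the admissible quadruples in $(S^+)^2\times(S^-)^2$.

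Let $L_\xi$ be the closed group of periods of $\Phi^+(\xi,\,\cdot\,)$. Four applications of \eqref{eq:hopf} give $[\xi,\xi';\eta,\eta']\in L_\xi$ for almost every admissible quadruple. By Fubini's theorem and continuity, for almost every $\xi$ this holds for all admissible choices of $\xi'\in S^+$ and $\eta,\eta'\in S^-$.

Fix such a $\xi$, and let $(\xi',\xi'',\eta,\eta')\in(S^+)^2\times(S^-)^2$ be admissible. By \eqref{eq:generic} we may translate this quadruple by an element of $\G$ so that $\eta$ and $\eta'$ become opposite to $\xi$. Then
\[
[\xi',\xi'';\eta,\eta']=[\xi,\xi'';\eta,\eta']-[\xi,\xi';\eta,\eta']\in L_\xi .
\]
Hence $L\subset L_\xi$ for almost every $\xi$.

\emph{Step 3: $L=\fa$.}
For $\xi,\xi'\in S^+$, the class of $q(\xi,\eta)-q(\xi',\eta)$ in $\fa/L$ does not depend on the choice of $\eta\in S^-$ opposite to both points. By \eqref{eq:generic}, any three points of $S^+$ have a common opposite in $S^-$. So this class has the form $u(\xi)-u(\xi')$ for a function $u\colon S^+\to\fa/L$. By \eqref{eq:q},
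\[
\vartheta(\g)=\beta^+(\g,\xi)-u(\g\xi)+u(\xi)\in\fa/L
\]
does not depend on $\xi\in S^+$. By the cocycle identity $\vartheta$ is a homomorphism, so it vanishes on $[\G,\G]$.

Let $\g\in[\G,\G]$ be loxodromic. Some point of $S^+$ is opposite to its repelling fixed point, so its attracting fixed point $\xi_\g$ lies in $S^+$. Taking $\xi=\xi_\g$, we see that the Jordan projection $\beta^+(\g,\xi_\g)$ of $\g$ lies in $L$.

The group $[\G,\G]$ is Zariski dense, because $G$ is semisimple. By Benoist's theorem \cite{Ben00} (see also \cite[Ch.~7]{BQ}), the Jordan projections of the loxodromic elements of a Zariski dense subgroup generate a dense subgroup of $\fa$. Thus $L=\fa$, and $\Phi$ is $A$-invariant.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\psi\in C_c^\infty(\G\bs X)$ be real. By temperedness we may write $\lambda=i\nu$ and regard $\sigma_\psi$ as a $W$-invariant measure $\sigma$ on $\fa^*$. Take $\Psi_1,\Psi_2$ from Proposition~\ref{prop:comparison}, and let $\tau=\langle\mathsf E(\,\cdot\,)\Psi_1,\Psi_2\rangle_m$. Define a tempered distribution $T$ on $\fa^*$ by
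\[
\hat T(H)=\int\theta(\nu,H)\,d\sigma(\nu)-\hat\tau(H).
\]
This function is continuous and polynomially bounded, since $\sigma$ has finite moments. By \eqref{eq:constantterm} and Proposition~\ref{prop:comparison} it decays exponentially on every regular cone.

We have $\varpi(-i\partial_H)\theta(\nu,H)=\sum_w\mathbf b(w\nu)e^{iw\nu(H)}$ for regular $\nu$, and by continuity for all $\nu$. Since $\sigma$ is $W$-invariant, it follows that
\[
\varpi T=|W|\,\mathbf b\,\sigma-\varpi\,\tau
\]
on all of $\fa^*$, including the walls. By Lemma~\ref{la:riesz} this measure vanishes on narrow sets. So does $\varpi\tau$, by Proposition~\ref{prop:flow} and because $\varpi(0)=0$. As $\mathbf b$ has no zeros, $\sigma$ vanishes on narrow sets, and hence on their $W$-translates.

Let $D\in\mathbb D(G/K)$ be symmetric and elliptic of positive order. Then $p(\nu)=\HC(D)(i\nu)$ is a real polynomial with $|p(\nu)|\to\infty$ as $\nu\to\infty$. For $D=\Delta$ it is $\|\rho\|^2+\|\nu\|^2$. By Lemma~\ref{la:strata}, $\sigma(p\inv(\mathcal N))=0$ for every Borel null set $\mathcal N$. So the spectral measure $p_*\sigma$ of $D$ at $\psi$ is absolutely continuous. The functions $\psi$ span a dense subspace of $L^2(\G\bs X)$, and the theorem follows.\qed

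\section{Non-tempered quotients}\label{sec:nontempered}

For positive definite $\varphi_\lambda$ let $\pi_\lambda$ be the associated spherical representation, with $K$-fixed unit vector $e_\lambda$. Suppose that $\lambda\in i\fa^*$ is regular and that $v$ is a smooth vector. Then $E(g)=\langle\pi_\lambda(g)e_\lambda,v\rangle$ is the Poisson transform of a smooth function on $K/M$. We use three facts from the work of van den Ban and Schlichtkrull.
\begin{enumerate}
\item[(a)] There are smooth functions $p_w$ on $G$ such that
\[
e^{\rho(H)}E(ga_H)-\sum_{w\in W}p_w(g)\,e^{w\lambda(H)}\longrightarrow0
\]
as $H\to\infty$ in a regular cone \cite[Theorem~3.5]{vdBS87}.
\item[(b)] For a fixed function on $K/M$ this expansion is locally uniform in $\lambda$ \cite[Theorem~3.6]{vdBS87}. By the uniform boundedness principle,
\[
e^{\rho(H)}|E(ga_H)|\le C\|v\|_d
\]
for some $K$-Sobolev norm $\|\cdot\|_d$. Here $g$ is fixed, $H$ ranges over a regular cone, and $\lambda$ ranges over a compact set of regular elements of $i\fa^*$.
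\item[(c)] If all $p_w$ vanish on a nonempty open subset of $G$, then $E=0$ \cite[Theorem~4.1]{vdBS89}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Choose $k_0\in K$ and a unit vector $H_0\in\fa_+$ such that the ray $k_0a_{tH_0}o$ ends in the interior of $\mathcal U$. For $\varepsilon\in(0,1)$ put
\[
B_t=\{H\in\fa\mid\|H-tH_0\|\le\varepsilon t\}.
\]
Fix $\varepsilon$ and a compact neighborhood $V$ of the identity in $G$ so small that the following hold.
\begin{enumerate}
\item[(i)] $B_1\subset\fa_+$, and $(1-s)\rho(H)\ge5\varepsilon\|\rho\|$ for $H\in B_1$.
\item[(ii)] For large $t$, the $2\varepsilon t$-neighborhood of $k_0V^2\exp(B_t)\,o$ lies in $\mathcal U$.
\end{enumerate}

\emph{Step 1: a multiplier.}
Let $\zeta\in C_c^\infty(\fa)$ be supported in the unit ball and equal to $1$ on the ball of radius $1/2$. For $\delta>0$ put
\[
h_t(H)=\zeta\bigl(H/(\varepsilon t)\bigr)\,(2\pi\delta t)^{-r/2}e^{-\|H\|^2/(2\delta t)}.
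\]
Let $\ell=2\|\rho\|+1$. For $\|H\|\ge\varepsilon t/2$ the Gaussian factor is at most $e^{-\varepsilon\|H\|/(4\delta)}$. So we can fix $\delta$ so small that
\[
\int h_t(H)e^{\lambda(H)}\,dH=e^{\delta t\langle\lambda,\lambda\rangle/2}+O(e^{-\ell t})
\qquad\text{uniformly for }\|\Re\lambda\|\le\|\rho\|.
\]
Choose $R>0$ with $\delta(R^2-\|\rho\|^2)\ge2\ell$.

Let $\nu_0\in\fa^*$ have distance greater than $R$ from all root hyperplanes, and let $\mathcal B$ be the closed ball of radius $R$ around $\nu_0$. We show that $i\nu_0$ is not an eigenvalue. Put
\[
m_t(\lambda)=\sum_{w\in W}\int h_t(H)\,e^{(w\lambda-i\nu_0)(H)}\,dH .
\]
By \eqref{eq:unitary}, a positive definite parameter with imaginary part in $\mathcal B$ lies in $i\mathcal B$. Therefore $m_t=O(e^{-\ell t})$ on all positive definite parameters outside $W(i\mathcal B)$. On $i\mathcal B$ the functions $m_t$ are uniformly bounded and converge pointwise to the indicator function of $\{i\nu_0\}$.

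By the Paley--Wiener theorem \cite[Ch.~IV, Theorem~7.1]{Hel84} there is a smooth bi-$K$-invariant function $k_t$, supported in $\{\|\kappa\|\le\varepsilon t\}$, with $\pi_\lambda(k_t)e_\lambda=m_t(\lambda)e_\lambda$. Every derivative of $h_t$ is bounded in $L^1$ for $t\ge1$. By the inversion formula $k_t$ is then uniformly bounded, so $\|k_t\|_{L^1}=O(e^{3\varepsilon\|\rho\|t})$.

\emph{Step 2: the geometric side.}
Let $f'\in C_c^\infty(X)$ be arbitrary, and let $f\in C_c^\infty(G)$ be real and supported in $k_0V$. Let $\psi'$ and $\psi$ be their sums over $\G$. For $g\in V$ and $H\in B_t$ consider
\begin{align*}
I_t(H)&=e^{\rho(H)}\langle\mathsf R(ga_H)\mathsf R(k_t)\psi',\psi\rangle\\
&=e^{\rho(H)}\sum_{\g\in\G}\int_Gk_t(h)\int_Gf'(\g\inv xga_Hh)f(x)\,dx\,dh .
\end{align*}
The inner integral is $O(e^{-2\rho(H)})$ uniformly in $\g$ and $h$, because $\cC\cap a_H\cC a_H\inv$ has volume $O(e^{-2\rho(H)})$ for compact $\cC$.

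If $\g$ contributes, then $d(\g o,xga_Ho)\le\varepsilon t+O(1)$ for some $x\in k_0V$. Hence $\|\kappa(\g)-H\|\le\varepsilon t+O(1)$, and $\g o\in\mathcal U$ for large $t$ by (ii). By \eqref{eq:sparse} there are $O(e^{s\rho(H)+\varepsilon\|\rho\|t})$ such elements. With (i) we obtain
\begin{equation}\label{eq:geometric}
\sup_{H\in B_t}|I_t(H)|=O(e^{-\varepsilon\|\rho\|t}).
\end{equation}

\emph{Step 3: the spectral side.}
Let $\sigma=\sigma_{\psi'}$. The subrepresentation generated by $\psi'$ is $\int^\oplus\pi_\lambda\,d\sigma(\lambda)$, with $\psi'$ corresponding to $(e_\lambda)$. Let $(v_\lambda)$ be the projection of $\psi$ to it, and put $E_\lambda(g)=\langle\pi_\lambda(g)e_\lambda,v_\lambda\rangle$. Since $\psi$ is a smooth vector, $\int\|v_\lambda\|_d^2\,d\sigma<\infty$ for all $d$. We have
\[
I_t(H)=\int m_t(\lambda)\,e^{\rho(H)}E_\lambda(ga_H)\,d\sigma(\lambda).
\]
Outside $i\mathcal B$ we use $|E_\lambda|\le\|v_\lambda\|$ and $\rho(H)\le2\|\rho\|t$. This part of the integral is $O(e^{-t})$. By (b) and dominated convergence, the part over $i\mathcal B\smallsetminus\{i\nu_0\}$ tends to zero uniformly on $B_t$.

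Let $u$ be the projection of $\psi'$ to the joint eigenspace for $i\nu_0$, and put
\[
E(g)=\sigma(\{i\nu_0\})\,E_{i\nu_0}(g)=\int_Gu(xg)f(x)\,dx .
\]
By \eqref{eq:geometric}, $e^{\rho(H)}E(ga_H)\to0$ uniformly on $B_t$. By (a), so does the trigonometric polynomial $\sum_wp_w(g)e^{iw\nu_0(H)}$. Its frequencies are distinct and the radius of $B_t$ tends to infinity, so $p_w(g)=0$ for all $w\in W$ and $g\in V$. By (c), $E=0$.

Letting $f$ converge to the Dirac measure at $k_0$, we get $u=0$. Since $\psi'$ ranges over a dense subspace of $L^2(\G\bs X)$, the eigenspace is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:large}]
By Theorem~\ref{thm:sparse}, condition \eqref{eq:sparse} fails at every point of $X(\infty)$. In particular the limit set is $X(\infty)$.

Suppose that $\psi_\G(H)<\rho(H)$ for some nonzero $H\in\overline{\fa_+}$. By the definition of $\psi_\G$, the sum of $e^{-s\rho(\kappa(\g))}$ over all $\g$ with $\kappa(\g)$ in a small cone around $H$ then converges for some $s<1$. This gives \eqref{eq:sparse}, a contradiction. So $\psi_\G\ge\rho$ on $\overline{\fa_+}$.

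By Theorem~\ref{thm:main} and \eqref{eq:tempered}, the inequality is strict at some point. Since $\psi_\G$ is concave \cite{Qui02}, it is strict on all of $\fa_+$.
\end{proof}

\section{Examples}\label{sec:examples}

All subgroups in this section are torsion-free and Zariski dense.

\subsection*{Rank one}
Here \eqref{eq:tempered} says that the critical exponent $\delta_\G$ is at most half of the volume entropy. Thus every non-elementary hyperbolic surface with $\delta_\G\le1/2$ has purely absolutely continuous spectrum, whatever its topology. Theorem~\ref{thm:main} also covers Patterson's infinitely generated groups of the first kind with small critical exponent \cite{Pat83}, which have no wandering boundary point.

A convex cocompact surface with $1/2<\delta_\G<1$ has the eigenvalue $\delta_\G(1-\delta_\G)$ at the bottom of its spectrum. This number can be arbitrarily close to $1/4$, so the threshold in Theorem~\ref{thm:main} is sharp.

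\subsection*{Products and selfjoinings}
Products of the surfaces just described show that the threshold is sharp in every rank. For a product of convex cocompact surfaces with critical exponent $1/2$ we have $\psi_\G=\rho$ on the whole chamber.

Let $\G\subset G_1\times G_2$ be such that both projections are injective with discrete image. Volume comparison in each factor gives $\psi_\G\le2\rho_1$ and $\psi_\G\le2\rho_2$. Hence $\psi_\G\le\rho_1+\rho_2=\rho$; compare \cite{EO,WW2}. So every Zariski dense selfjoining of two discrete faithful representations has purely absolutely continuous Laplace spectrum. No finiteness assumption on the underlying group is needed.

\subsection*{Anosov subgroups}
Let $G$ have rank at least two and Lie algebra different from $\mathfrak{sl}_3(\R)$, $\mathfrak{sl}_3(\C)$, $\mathfrak{sl}_3(\mathbb H)$ and $\mathfrak e_{6(-26)}$. By \cite[Theorem~1.4]{LWW}, condition \eqref{eq:tempered} holds whenever the limit cone of $\G$ is contained in $\fa_+\cup\{0\}$. By \cite{KMO} it also holds for Hitchin subgroups of $SL_n(\R)$ for all $n\ge3$.

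\begin{corollary}
The Laplacian of $\G\bs X$ has purely absolutely continuous spectrum in each of the following cases.
\begin{enumerate}
\item $G$ is as above and the limit cone of $\G$ meets the walls only at the origin. This includes all Borel Anosov subgroups and their Zariski dense subgroups.
\item $\G$ is a Hitchin subgroup of $SL_n(\R)$ with $n\ge3$.
\end{enumerate}
\end{corollary}

\end{document}
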